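\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sign}{\mathrm{Sign}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\str}{\mathrm{str}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}
\title{Relative $\eta$-invariants and coarsely embeddable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the relative $\eta$-invariants of the signature operator are oriented homotopy invariants for every torsion-free group that coarsely embeds into Hilbert space. In particular, for any fundamental group, the invariant of a unitary representation with torsion-free image is a homotopy invariant. The main step places the signature of any nonsingular Hermitian form over the group ring in the image of the full assembly map, even when that map is not surjective.
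\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed oriented Riemannian manifold of odd dimension, $f:M\to B\Gamma$ a continuous map and $\sigma:\Gamma\to U(k)$ a representation. The relative $\eta$-invariant $\rho_\sigma(M,f)$ of \cite{APS2} is the $\eta$-invariant of the signature operator twisted by $\sigma$, minus $k$ times the untwisted one. Using the $L^2$-$\eta$-invariant instead gives the Cheeger-Gromov invariant $\rho_{(2)}(M,f)$ \cite{CG}, which we consider in dimensions $4m-1$. Neither depends on the metric. Weinberger \cite{Wei} conjectured that $\rho_\sigma$ is an oriented homotopy invariant when $\Gamma$ is torsion-free, and Mathai \cite{Mat} conjectured the same for $\rho_{(2)}$.

Keswani \cite{Kes,KesvN} proved both conjectures for groups whose assembly map
\[\mu:K_*^{top}(\Gamma)\to K_*(C^*(\Gamma))\]
into the \emph{full} group $C^*$-algebra is an isomorphism. Piazza-Schick \cite{PS}, Higson-Roe \cite{HReta} and Deeley-Goffeng \cite{DG} gave other proofs under this hypothesis. It fails for every infinite group with property (T). The conjectures also follow from the $L$-theoretic isomorphism conjecture \cite{Wei,Chang}, and Chang-Weinberger \cite{CW} treat torsion-free discrete subgroups of $SL_n(\R)$.

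Our result does not require the surjectivity of either of these assembly maps.

\begin{theorem}\label{main}
Let $\Gamma$ be a countable group which coarsely embeds into Hilbert space or, more generally, has the convex Baum-Connes property of Definition \ref{convex}. Let $u:M'\to M$ be an orientation preserving homotopy equivalence of closed odd-dimensional manifolds and $f:M\to B\Gamma$ a continuous map. If $\Gamma$ is torsion-free, then
\[\rho_\sigma(M',f\circ u)=\rho_\sigma(M,f)\quad\mbox{and}\quad \rho_{(2)}(M',f\circ u)=\rho_{(2)}(M,f),\]
for every finite-dimensional unitary representation $\sigma$. If $\Gamma$ has torsion, both differences are rational.
\end{theorem}

Exact groups are coarsely embeddable. The theorem therefore covers all torsion-free groups of finite asymptotic dimension, all countable torsion-free linear groups over any field \cite{GHW}, and all torsion-free subgroups of $\mathrm{Out}(F_n)$ \cite{BGH}. To our knowledge the conjectures were open for each of these classes. Since $\sigma$ is itself linear, we obtain a statement with no assumption on the fundamental group.

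\begin{cor}\label{image}
If $\sigma:\pi_1(M)\to U(k)$ has torsion-free image, then $\rho_\sigma(M)$ is an oriented homotopy invariant.
\end{cor}

The closest earlier result is due to Guentner-Higson-Weinberger \cite{GHW}. In this situation it gives homotopy invariance modulo $\mathbb Z[1/2]$.

For an invertible self-adjoint matrix $a$ over a $C^*$-algebra, write
\[\Sign(a):=[1_{(0,\infty)}(a)]-[1_{(-\infty,0)}(a)]\in K_0.\]
Theorem \ref{main} is deduced from the following result, in which torsion is allowed.

\begin{theorem}\label{forms}
Let $\Gamma$ have the convex Baum-Connes property. If $h=h^*\in M_n(\C[\Gamma])$ is invertible in $M_n(\C[\Gamma])$, then $\Sign(h)\in K_0(C^*(\Gamma))$ lies in the image of $\mu$.
\end{theorem}

Invertibility over $C^*(\Gamma)$ would not suffice, as Kazhdan projections show. An inverse over $\C[\Gamma]$ allows us to tensor $h$ with actions that are not unitary.

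Let us explain the idea. A coarsely embeddable group satisfies the full Baum-Connes conjecture with coefficients over a compact convex $\Gamma$-space $P$. Higson \cite{Hig} and Skandalis-Tu-Yu \cite{STY} used such spaces to prove injectivity of $\mu$. For a statement about its image we need a transfer to $P$ that can be undone. We construct finite complexes of words which have the homology of a point and on which $\Gamma$ acts up to homotopy, with uniform bounds. Averaging along a word gives a point of $P$. A cancellation between anticommuting operators shows that functions on $P$ almost commute with the differential. Forms are transferred by means of the multiplicative hyperbolic form of a homotopy action, an idea taken from the work of Bartels-L\"uck \cite{BL} on the Farrell-Jones conjecture. The new ingredient is Proposition \ref{transfer}, which holds for every group and whose norm estimates replace the dimension bounds used in that work.

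We do not prove the conjectures for all torsion-free groups; see Remark \ref{finalremark}.

The paper is organized as follows. Section \ref{prelim} collects what we need about assembly and signatures. The complexes of words are constructed in Section \ref{words}. Theorem \ref{forms} is proved in Section \ref{assembly}, and the results on $\eta$-invariants in Section \ref{rigidity}.

\section{Preliminaries on assembly and signatures}\label{prelim}

Throughout, $\Gamma$ is countable and crossed products are full. For a separable $\Gamma$-$C^*$-algebra $B$, we denote the assembly map by $\mu_B:K^{top}_*(\Gamma;B)\to K_*(B\rtimes\Gamma)$. The functor $K_*^{top}(\Gamma;-)$ commutes with direct sums and takes equivariant extensions to six-term exact sequences \cite[Sections 4 and 7]{CE}.

\subsection{The convex Baum-Connes property}

\begin{define}\label{convex}
The group $\Gamma$ has the \emph{convex Baum-Connes property} if it acts by affine homeomorphisms on a nonempty compact convex metrizable subset $P$ of a locally convex space, in such a way that $\mu_B$ is an isomorphism for every separable $\Gamma$-$C(P)$-algebra $B$.
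\end{define}

Here a $\Gamma$-$C(P)$-algebra is a $\Gamma$-$C^*$-algebra with a unital equivariant $*$-homomorphism from $C(P)$ to the center of its multiplier algebra. When $P$ is a point, the property is the full Baum-Connes conjecture with coefficients. The next two statements are known.

\begin{prop}[cf. \cite{STY}]\label{ce}
A countable group that coarsely embeds into Hilbert space has the convex Baum-Connes property.
\end{prop}

\begin{proof}
For a coarse embedding $\iota$, put $k_0(x,y)=\|\iota(x)-\iota(y)\|^2$. There are functions $c_\pm:\Gamma\to[0,\infty)$, with $c_-$ proper, such that $c_-(x^{-1}y)\le k_0(x,y)\le c_+(x^{-1}y)$. Let $P\subseteq\R^{\Gamma\times\Gamma}$ be the closed convex hull of the left translates of $k_0$. Every $k\in P$ is a kernel of negative type with the same bounds. Hence $P$ is compact, and $(k,g)\mapsto k(1,g)$ is a continuous proper function of negative type on the groupoid $P\rtimes\Gamma$.

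By Tu's theorem \cite{Tu}, a groupoid with such a function is $K$-amenable and satisfies the Baum-Connes conjecture with coefficients. Its assembly map with coefficients in $B$ is identified with $\mu_B$; see \cite{STY,CEO}.
\end{proof}

\begin{lemma}[cf. \cite{Hig}]\label{novikov}
If $\Gamma$ has the convex Baum-Connes property, then $\mu$ is injective. In particular, the Novikov conjecture holds for $\Gamma$.
\end{lemma}

\begin{proof}
The space $P$ is equivariantly contractible for every finite subgroup. By \cite[Proposition 3.7]{Hig}, the map $K_*^{top}(\Gamma)\to K_*^{top}(\Gamma;C(P))$ is therefore an isomorphism. Its composition with the isomorphism $\mu_{C(P)}$ factors through $\mu$.
\end{proof}

\subsection{Signatures of complexes}

The following lemma is a variant of an observation of Higson and Roe \cite{HRSur1}.

\begin{lemma}\label{invertible}
Let $b,J,U,V$ be elements of a unital $C^*$-algebra such that
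\begin{enumerate}
\item $b^2=0$, and $J$ is a self-adjoint unitary with $Jb=-b^*J$;
\item $U$ and $V$ commute with $b$, and $H:=JU$ is self-adjoint;
\item $UV-1$ and $VU-1$ are each of the form $bk+kb$.
\end{enumerate}
Then $b+b^*+H$ is invertible.
\end{lemma}

\begin{proof}
Represent the algebra faithfully on a Hilbert space. Then $H$ is a chain map from the differential $b$ to the differential $-b^*$, and it is an isomorphism on homology. Its mapping cone $\delta=\left(\begin{smallmatrix}b&0\\H&b^*\end{smallmatrix}\right)$ therefore satisfies $\ker\delta=\mathrm{im}\,\delta$. So $\delta$ has closed range and $\delta+\delta^*$ is invertible. This operator is unitarily equivalent to $(b+b^*+H)\oplus(b+b^*-H)$.
\end{proof}

\section{The complexes of words}\label{words}

In this section $\Gamma$ is arbitrary, and $S=S^{-1}\subseteq\Gamma$ is a finite set containing $1$. The parameter $T\ge10$ is an integer, and $C$ denotes constants depending only on $S$. Commutators are graded.

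\begin{define}\label{tame}
Let $(E_T)$ be a sequence of finite-dimensional Hilbert spaces, each with an orthogonal basis whose elements $e$ are assigned finitely supported probability measures $\nu(e)$ on $\Gamma$. For $F\in\ell^\infty(\Gamma)$, let $m_F$ be the diagonal operator which multiplies $e$ by $\int F\,\mathrm d\nu(e)$. A sequence of operators $x=(x_T)$ is \emph{$g$-tame} if $\sup_T\|x_T\|<\infty$ and
\[\lim_{T\to\infty}\|x_Tm_F-m_{gF}x_T\|=0\quad\mbox{for all }F\in\ell^\infty(\Gamma).\]
Here $(gF)(y)=F(g^{-1}y)$. We say \emph{tame} for $1$-tame.
\end{define}

The product of a $g$-tame and a $g'$-tame sequence is $gg'$-tame, and the adjoint of a $g$-tame sequence is $g^{-1}$-tame. We use the same terms for operators between subspaces spanned by basis vectors.

\begin{prop}\label{transfer}
There are finite-dimensional chain complexes $(E_T,d)$, with homogeneous bases and measures as in Definition \ref{tame}, and chain maps $\varphi_g$ for $g\in S$, with the following properties.
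\begin{enumerate}
\item The homology of $E_T$ is $\C$, in degree $0$, and each $\varphi_g$ acts on it as the identity.
\item The operators $d$ and $\varphi_g$ have real matrices, $d$ is tame and $\varphi_g$ is $g$-tame.
\item If $g_1\cdots g_i=g_1'\cdots g_j'=g$, with all factors in $S$ and $0\le i,j\le2$, then
\[\varphi_{g_1}\cdots\varphi_{g_i}-\varphi_{g_1'}\cdots\varphi_{g'_j}=[d,k]\]
for a $g$-tame $k$ of degree one. Empty products are equal to $1$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section.

\subsection{The complex and its measures}

We use a finite alphabet in which each letter $a$ has a degree $|a|$, a length $\ell(a)$ and a value $\bar a\in\Gamma$. On words, degrees and lengths add and values multiply. The letters are of two kinds.
\begin{enumerate}
\item For $g\in S$ there is a letter $a_g$ of degree $0$, length $1$ and value $g$.
\item Let $v\ne v'$ be words in the letters $a_g$, each with at most two letters and possibly empty, such that $\bar v=\bar v'$. For each such ordered pair there is a letter $r$ of degree $1$, length $2$ and value $\bar v$.
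\end{enumerate}
Let $\cA$ be the free unital algebra on this alphabet, with the graded derivation given by $da_g=0$ and $dr=v-v'$. Define a character by $\varepsilon(a_g)=1$ and $\varepsilon(r)=0$, and put $I=\ker\varepsilon$. Let $E$ be the mapping cone of the inclusion $I\subseteq\cA$:
\[E=\cA\oplus I[1],\qquad d(x,y)=(dx+y,-dy).\]
It has a basis consisting of the vectors
\[w:=(w,0)\quad\mbox{and}\quad w|a:=(0,wa-\varepsilon(a)w),\]
where $w$ is a word and $a$ a letter. We call $w$ the \emph{stem} of either vector.

Put $\ell(w|a)=\ell(wa)$, and let $E^{\le n}$ be spanned by the basis vectors of length at most $n$. Since $d$ does not increase length, $E^{\le n}$ is a subcomplex. It is the cone of the inclusion of $\ker\varepsilon$ into the span of the words of length at most $n$. Thus $(x,y)\mapsto\varepsilon(x)$ identifies its homology with $\C$.

Left multiplication defines operators $L_a(x,y)=(ax,(-1)^{|a|}ay)$. For a word $v$, let $L_v$ be the corresponding product. Then
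\begin{equation}\label{left}
[d,L_{a_g}]=0\quad\mbox{and}\quad[d,L_r]=L_v-L_{v'}.
\end{equation}

Now fix $T$ and put $\lambda(w)=1+(T-\ell(w))_+$. We make the basis orthogonal, with
\[\|w\|=1\quad\mbox{and}\quad\|w|a\|=\lambda(w)^{1+|a|}.\]
For a word $w=c_1\cdots c_n$, define the probability measure
\[\nu(w)=\frac1{\max(\ell(w),T)}\Big(\sum_{i=1}^n\ell(c_i)\,\delta_{\overline{c_1\cdots c_i}}+(T-\ell(w))_+\,\delta_{\bar w}\Big).\]
The measure of a basis vector is that of its stem. Adding a letter $a$ on the left changes the measure in parentheses by at most $4$ in $\ell^1$-norm, apart from translation by $\bar a$. Adding it on the right changes it by at most $2\lambda(w)$. Consequently,
\begin{equation}\label{measures}
\|\nu(aw)-\bar a\,\nu(w)\|_1\le C/T\quad\mbox{and}\quad\|\nu(wa)-\nu(w)\|_1\le C\lambda(w)/T.
\end{equation}

From now on all operator norms are taken on $E^{\le4T}$ or its subcomplexes. The operator $L_a$ maps the basis injectively to itself, up to sign, and $\lambda(aw)\le\lambda(w)$. So $\|L_a\|\le1$, and $L_a$ is $\bar a$-tame by \eqref{measures}.

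\subsection{The commutator estimate}

The differential changes a word at up to $4T$ places, and each change moves its measure by $O(1/T)$. The triangle inequality thus only shows that $[d,m_F]$ is bounded. The next lemma gains a factor $\sqrt T$.

\begin{lemma}\label{cancel}
Give $\cA$ the inner product in which words are orthonormal. Let $r$ be a letter of degree one, $v$ one of the two words in $dr$, and $c\in\ell^\infty(\Gamma)$. Define
\[\theta_c(w)=\sum_{w=w_1rw_2}(-1)^{|w_1|}c(\bar w_1)\,w_1vw_2.\]
On the span of the words with at most $n$ letters, $\|\theta_c\|\le C\|c\|_\infty\sqrt{n+1}$.
\end{lemma}

\begin{proof}
Let $v$ have $k\in\{0,1,2\}$ letters. Write $\theta_c=\sum_i\vartheta_i$, where $\vartheta_i$ acts on the $i$-th letter. Each $\vartheta_i$ has norm at most $\|c\|_\infty$. Its adjoint replaces an occurrence of $v$ that starts at place $i$ by $r$. If $k=0$, it inserts $r$ as the $i$-th letter.

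A replacement of either kind preserves the value of every prefix containing it, and changes the parity of that prefix. Replacements at separated places therefore anticommute, once the shift of indices is taken into account:
\[\vartheta_j^*\vartheta_i=-\vartheta_i\vartheta^*_{j-k+1}\quad(j\ge i+3),\qquad
\vartheta_j^*\vartheta_i=-\vartheta_{i-k+1}\vartheta_j^*\quad(i\ge j+3).\]
It follows that
\[\theta_c^*\theta_c+\theta_c\theta_c^*=\sum_{|i-j|\le2}\vartheta_j^*\vartheta_i+\sum_{|i-j|\le3-k}\vartheta_i\vartheta_j^*.\]
At most $C(n+1)$ terms on the right are nonzero on words with at most $n$ letters. Since $\theta_c\theta_c^*\ge0$, this proves the estimate.
\end{proof}

Let $\chi$ be the diagonal operator which multiplies $e$ by $\min\big(1,(\ell(e)/T-2)_+\big)$. It is $0$ in lengths at most $2T$ and $1$ in lengths at least $3T$.

\begin{lemma}\label{commutator}
We have $\|[d,m_F]\|\le C\|F\|_\infty T^{-1/2}$ and $\|[d,\chi]\|\le CT^{-1/2}$.
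\end{lemma}

\begin{proof}
Write $d=d_{st}+d_{end}$, where $d_{st}$ consists of the terms that differentiate the stem.

The operator $d_{end}$ vanishes on the vectors $w$. It sends $w|a$ to a combination of $wa$, $w$ and, when $|a|=1$, vectors $w|a_g$ and $wa_g|a_{g'}$. Its matrix has at most $C$ nonzero entries in each row and column. Each term lowers the exponent of $\lambda$ in the norm, so in the normalized basis the entries in the column of $w|a$ are bounded by $C/\lambda(w)$. By \eqref{measures}, $\|[d_{end},m_F]\|\le C\|F\|_\infty/T$. Likewise $\|[d_{end},\chi]\|\le C/T$.

The vectors $w$ span a copy of $\cA$, and so do the normalized vectors $w|a$ for each fixed $a$. On each copy, $d_{st}$ is a sum of at most $C$ operators $\pm\theta\beta$. Here $\theta$ is an operator from Lemma \ref{cancel} with $c=1$, and $\beta$ is a function of $\ell(w)$, bounded by $9$, which accounts for the normalization. As $\beta$ commutes with $m_F$ and $\chi$, it is enough to consider $\theta$.

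The operator $\theta$ lowers length by a constant between $0$ and $2$. Hence, for any function $\alpha$ of the length, Lemma \ref{cancel} gives
\begin{equation}\label{lip}
\|[\theta,\alpha]\|\le C\sqrt T\,\mathrm{Lip}(\alpha).
\end{equation}
This proves the assertion about $\chi$.

Next, write $m_F=\alpha_1N_F+\alpha_2G_F$, where the four operators are diagonal with entries
\begin{gather*}
\alpha_1=1/\max(\ell(w),T),\qquad \alpha_2=(T-\ell(w))_+/T,\\
N_F=\sum_i\ell(c_i)F(\overline{c_1\cdots c_i}),\qquad G_F=F(\bar w)
\end{gather*}
at $w=c_1\cdots c_n$. Replacing $r$ by $v$ does not change $\bar w$, so $[\theta,G_F]=0$. It changes only those summands of $N_F$ that belong to $r$ and $v$, and these depend only on the value of the preceding prefix. Thus $[\theta,N_F]=\theta_c$ for a function $c$ with $\|c\|_\infty\le4\|F\|_\infty$. Finally,
\[\|\alpha_1\|\le T^{-1},\quad\mathrm{Lip}(\alpha_1)\le T^{-2},\quad\mathrm{Lip}(\alpha_2)\le T^{-1},\quad\|N_F\|\le4T\|F\|_\infty.\]
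The Leibniz rule, Lemma \ref{cancel} and \eqref{lip} now give $\|[\theta,m_F]\|\le C\|F\|_\infty T^{-1/2}$.
\end{proof}

\subsection{The homotopy action}

Left multiplication increases length. We compensate by deleting letters at the other end of a long word.

\begin{lemma}\label{retraction}
There are tame operators $R$ and $k_0$ on $E^{\le4T}$, with real matrices and not increasing length, such that
\[R=1-[d,k_0],\qquad\varepsilon R=\varepsilon,\qquad R(E^{\le3T+2})\subseteq E^{\le3T}.\]
\end{lemma}

\begin{proof}
Define $t:\cA\to\cA$ by $t(1)=1$ and $t(wa)=\varepsilon(a)w$. Put $\kappa(x,y)=(0,x-tx)$, so that $\kappa(wa)=w|a$. The operator $q:=1-[d,\kappa]$ is given by $q(x,y)=(tx,\,ty-(dt-td)x)$. On basis vectors of positive length this reads
\[q(wa)=\big(\varepsilon(a)w,\;(-1)^{|w|}t(w\,da)\big),\qquad q(w|a)=\big(0,\;\varepsilon(a)(w-tw)\big).\]
The element $t(w\,da)\in I$ is a combination of $w-tw$ and elements $wa_g-w$. Hence $q$ strictly lowers positive lengths, and each of its terms deletes at most two letters from the right end of the stem. Its matrix has at most $C$ nonzero entries in each row and column, each bounded by $C$.

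The operators $\chi\kappa$ and $\chi q$ involve only stems of length at least $T$, where $\lambda=1$. They are therefore tame, by the second estimate in \eqref{measures}. Put
\[R_1:=1-[d,\chi\kappa]=(1-\chi)+\chi q-[d,\chi]\kappa.\]
The last term vanishes in lengths at most $2T$, and $\kappa$ has norm at most one in the remaining lengths. So this term tends to zero in norm by Lemma \ref{commutator}, and $R_1$ is tame.

Since $[d,\chi]$ strictly lowers length, $R_1(E^{\le n})\subseteq E^{\le n-1}$ for $n\ge3T$. Also $\varepsilon R_1=\varepsilon$, because $\varepsilon d=0$ and $\varepsilon\chi\kappa=0$. Take $R=R_1^2$ and $k_0=\chi\kappa(1+R_1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Put $E_T=E^{\le3T}$ and $\varphi_g=RL_{a_g}|_{E_T}$. These are $g$-tame chain maps which preserve $\varepsilon$, so (1) holds. On $E_T$ we have
\begin{gather*}
1=R+[d,k_0],\qquad\varphi_g\varphi_{g'}=RL_{a_ga_{g'}}-[d,RL_{a_g}k_0L_{a_{g'}}],\\
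RL_v-RL_{v'}=[d,RL_r],
\end{gather*}
the last by \eqref{left}. All the homotopies displayed map $E_T$ to itself, so (3) holds. The only missing property is the uniform boundedness of $d$, which we obtain by truncation.

Let $D=d+d^*$ on $E_T$. By Lemma \ref{commutator}, $\|[D,m_F]\|\to0$. The inequality $\|[e^{isD},m_F]\|\le|s|\,\|[D,m_F]\|$ and the Fourier transform show that $u(D)$ is tame if $u$ is smooth and $u'$ has compact support. By uniform approximation, the same holds for every continuous $u$ with finite limits at $\pm\infty$. The homogeneous components of a tame operator are tame, as one sees by averaging over the circle action defined by the grading.

Put
\[d'=d\,\max(1,|D|)^{-1}\quad\mbox{and}\quad c=(1-D^2)_+.\]
Then $d'$ is a differential. It is tame, being a component of $D':=D\max(1,|D|)^{-1}=d'+d'^*$. The operator $c$ is tame, commutes with $d$ and $d'$, and satisfies $cd=cd'$. Furthermore,
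\[1-c^2=[d,k_1]=[d',k_1'],\]
where $k_1$ and $k_1'$ are the components of degree one of the tame operators $(1-c^2)/D$ and $(1-c^2)/D'$, defined to be zero on $\ker D$.

Replace $d$ by $d'$ and $\varphi_g$ by $c\varphi_gc$. These are chain maps for $d'$. Property (1) persists, since $\ker D'=\ker D$ and $c=1$ on this space. Property (2) now holds. Property (3) follows from its version for $d$ and the identities
\begin{gather*}
c[d,k]c=[d',ckc],\qquad 1=c^2+[d',k_1'],\\
(c\varphi_gc)(c\varphi_{g'}c)=c\varphi_g\varphi_{g'}c-[d',c\varphi_gk_1\varphi_{g'}c].\qedhere
\end{gather*}
\end{proof}

\section{Hermitian forms and the assembly map}\label{assembly}

In this section we prove Theorem \ref{forms}. Write $h=\sum h_gg$ and $h^{-1}=\sum h'_gg$, with $h_g,h'_g\in M_n(\C)$. Choose $S$ containing both supports, and let $(E_T,d,\varphi_g)$ be as in Proposition \ref{transfer}.

\subsection{The multiplicative hyperbolic form}

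Let $\cE_T=\mathrm{End}(E_T)$ with the Hilbert-Schmidt inner product, linear in the second variable. We give the matrix unit indexed by $(e,e')$ the measure $\frac12(\nu(e)+\nu(e'))$. The associated diagonal operators are $X\mapsto\frac12(m_FX+Xm_F)$. It follows that $X\mapsto xXx'$ is $g$-tame whenever $x$ is $g$-tame and $x'$ is $g^{-1}$-tame.

Write $|X|\in\{0,1\}$ for parity, $\bar X$ for the entrywise conjugate, and $\str$ for the supertrace. Define
\[\partial X=[d,X],\quad b=e^{i\pi/4}\partial,\quad\Phi_gX=\varphi_gX\varphi_{g^{-1}},\quad\langle X,JY\rangle=i^{|X|}\str(\bar XY).\]

\begin{lemma}\label{hyperbolic}
The operators $b$ and $J$ are tame, and $\Phi_g$ is $g$-tame and commutes with $b$. Moreover:
\begin{enumerate}
\item $J$ is a self-adjoint unitary, $Jb=-b^*J$ and $\Phi_g^*J=J\Phi_{g^{-1}}$;
\item the operators $\Phi_g$ satisfy Proposition \ref{transfer}(3) with $b$ in place of $d$;
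\item $\ker(b+b^*)$ is spanned by an even unit vector $X_0$ with $\langle X_0,J\Phi_gX_0\rangle=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $J$ transposes matrix units up to scalars of modulus one, so it is unitary and commutes with the diagonal operators. The remaining tameness assertions follow from the preceding paragraph.

The form $\langle X,JY\rangle$ is Hermitian because $\str(XY)=(-1)^{|X||Y|}\str(YX)$. Since $d$ is real and $\str$ vanishes on commutators, we have $\langle\partial X,JY\rangle=-i\langle X,J\partial Y\rangle$ for both parities of $X$. This is the identity $Jb=-b^*J$. The last identity in (1) is
\[\str(\varphi_g\bar X\varphi_{g^{-1}}Y)=\str(\bar X\varphi_{g^{-1}}Y\varphi_g).\]

For (2), note that $\Phi_g\Phi_{g'}X=\varphi_g\varphi_{g'}X\varphi_{g'^{-1}}\varphi_{g^{-1}}$, so Proposition \ref{transfer}(3) applies on both sides of $X$. If $x,x_1,x',x_1'$ are chain maps with $x-x_1=[d,k]$ and $x'-x_1'=[d,k']$, then
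\[xXx'-x_1Xx_1'=(\partial K+K\partial)X,\quad\mbox{where}\quad KX=kXx'+(-1)^{|X|}x_1Xk'.\]
In our situation $K$ is tame for the required group element.

The homology of $\cE_T$ is one-dimensional. The orthogonal projection $X_0$ onto $\ker(d+d^*)$ is killed by $b$ and $b^*$ and fixed by $J$. The compression of $\varphi_g$ to $\ker(d+d^*)$ is the identity. This gives (3).
\end{proof}

\subsection{The coefficient algebra}

Let $P$ be as in Definition \ref{convex} and fix $p_0\in P$. Put $\cN=\prod_T\mathrm{End}(\cE_T)$, the algebra of bounded sequences, and let $\cN_0$ be the ideal of sequences tending to zero.

Define a unital $*$-homomorphism $\psi:C(P)\to\cN$ as follows. On a basis vector with measure $\nu$, the operator $\psi(f)$ is multiplication by $f\big(\sum_y\nu(y)\,yp_0\big)$. If $f$ is affine and $F(y)=f(yp_0)$, then $\psi(gf)$ is the diagonal operator associated with $gF$, for every $g$. Affine functions generate $C(P)$, so every $g$-tame sequence $x$ satisfies
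\begin{equation}\label{covariant}
x\psi(f)-\psi(gf)x\in\cN_0\quad\mbox{for all }f\in C(P).
\end{equation}

Choose separable closed subspaces $\cB_g\subseteq\cN$, for $g\in\Gamma$, consisting of sequences that satisfy \eqref{covariant}, and such that
\[\cB_g\cB_{g'}\subseteq\cB_{gg'},\quad\cB_g^*=\cB_{g^{-1}},\quad\cN_0\subseteq\cB_g,\quad\psi(C(P))\subseteq\cB_1.\]
We require them to contain $b$, $J$, the $\Phi_g$ and the finitely many homotopies of Lemma \ref{hyperbolic}(2), each in the appropriate subspace. The subspaces generated by these data have all the stated properties.

Let $\cK=\cK(\ell^2\Gamma)$, with matrix units $e_{y,y'}$. Define
\[\tilde B=\overline{\mathrm{span}}\{x\otimes e_{y,y'}:x\in\cB_{y^{-1}y'}\}\subseteq\cN\otimes\cK,\qquad B_0=\cN_0\otimes\cK,\qquad B=\tilde B/B_0.\]
The group $\Gamma$ acts on these separable algebras by left translation of the indices. The multipliers
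\[\Psi(f)=\sum_y\psi(y^{-1}f)\otimes e_{y,y}\]
depend equivariantly on $f$, and by \eqref{covariant} they are central modulo $B_0$. Thus $B$ is a $\Gamma$-$C(P)$-algebra.

For $x\in\cB_g$, put $x\cdot g:=(x\otimes e_{1,g})u_g\in\tilde B\rtimes\Gamma$, where $u_g$ are the canonical unitaries. Then
\[(x\cdot g)(x'\cdot g')=xx'\cdot gg'\quad\mbox{and}\quad(x\cdot g)^*=x^*\cdot g^{-1}.\]
These elements lie in the unital corner defined by the projection $1\cdot1$. We abbreviate $x\cdot 1$ to $x$.

Evaluation at $T$ is an equivariant homomorphism $\ev_T:\tilde B\to\mathrm{End}(\cE_T)\otimes\cK$. Its target is equivariantly Morita equivalent to $\C$, and we use this to identify its assembly map with $\mu$. The crossed product of the target is $\mathrm{End}(\cE_T)\otimes\cK\otimes C^*(\Gamma)$, and $\ev_T$ sends $x\cdot g$ to $x_T\otimes e_{1,1}\otimes g$.

\begin{prop}\label{lift}
There is a class $\xi\in K_0(\tilde B\rtimes\Gamma)$ with $(\ev_T)_*\xi=\Sign(h)$ for every $T$.
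\end{prop}

\begin{proof}
In the $n\times n$ matrices over the corner, put
\[U=\sum_gh_g\otimes(\Phi_g\cdot g),\qquad V=\sum_gh'_g\otimes(\Phi_g\cdot g),\qquad H=JU.\]
Both $U$ and $V$ commute with $b$. The element $H$ is self-adjoint, by Lemma \ref{hyperbolic}(1) and the identity $h_g^*=h_{g^{-1}}$.

For each $y\in S^2$ choose a factorization into at most two elements of $S$, the empty one for $y=1$. Let $\Phi_{(y)}$ be the corresponding product of the $\Phi_g$. By Lemma \ref{hyperbolic}(2), modulo elements of the form $bk+kb$,
\[VU\equiv\sum_y\Big(\sum_{gg'=y}h'_gh_{g'}\Big)\otimes(\Phi_{(y)}\cdot y)=1.\]
Similarly $UV\equiv1$. By Lemma \ref{invertible}, applied to $sU$ and $s^{-1}V$, the element $b+b^*+sH$ is invertible for every $s>0$. Define $\xi=\Sign(b+b^*+sH)$, which is independent of $s$.

Now evaluate at a fixed $T$, and let $\Pi$ be the projection onto $\C X_0$. By Lemma \ref{hyperbolic}(3), $\Pi H\Pi=h$, and $b+b^*$ is invertible on the complement of $\Pi$. Consider the path
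\[b+b^*+s\big(\Pi H\Pi+\tau(H-\Pi H\Pi)\big),\qquad\tau\in[0,1].\]
For small $s$ its block on the complement of $\Pi$ is invertible, and the Schur complement is $sh+O(s^2)$, uniformly in $\tau$. So the path consists of invertible self-adjoint elements. At $\tau=0$, the block on the complement anticommutes with the parity operator and has signature zero. Hence $(\ev_T)_*\xi=\Sign(h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Since $B$ is a $\Gamma$-$C(P)$-algebra, the image of $\xi$ in $K_0(B\rtimes\Gamma)$ equals $\mu_B(z)$ for some $z\in K_0^{top}(\Gamma;B)$. The map
\[\bigoplus_TK_1^{top}(\Gamma)=K_1^{top}(\Gamma;B_0)\to K_1^{top}(\Gamma;\tilde B)\]
is injective, because its compositions with the maps $(\ev_T)_*$ are the coordinate projections. By the six-term sequence, $z$ lifts to some $\tilde z\in K_0^{top}(\Gamma;\tilde B)$.

The class $\xi-\mu_{\tilde B}(\tilde z)$ vanishes in $K_0(B\rtimes\Gamma)$. The full crossed product is an exact functor, so this class comes from
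\[K_0(B_0\rtimes\Gamma)=\bigoplus_TK_0(C^*(\Gamma)).\]
It is therefore killed by $(\ev_T)_*$ for all large $T$. For such $T$,
\[\Sign(h)=(\ev_T)_*\xi=\mu\big((\ev_T)_*\tilde z\big).\qedhere\]
\end{proof}

\section{Rigidity results for relative $\eta$-invariants}\label{rigidity}

In this section $\Gamma$ has the convex Baum-Connes property and $\sigma:\Gamma\to U(k)$ is a representation.

\subsection{Signatures of Poincar\'e complexes}

For an oriented Poincar\'e complex or pair $Y$ over $B\Gamma$, let $\sign_\sigma(Y)$ be the signature with coefficients in $\sigma$. Let $\sign_{(2)}(Y)$ be the $L^2$-signature, which we consider in dimensions divisible by four; see \cite{LS}.

\begin{theorem}\label{poincare}
Let $Y$ be a finite oriented Poincar\'e complex of even dimension with a map to $B\Gamma$. Then $\sign_{(2)}(Y)$ is rational. If $\Gamma$ is torsion-free, then
\[\sign_\sigma(Y)=k\,\sign(Y)\quad\mbox{and}\quad\sign_{(2)}(Y)=\sign(Y).\]
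\end{theorem}

\begin{proof}
Since $2$ is invertible in $\C[\Gamma]$, algebraic surgery \cite{Ran} represents the symmetric signature of $Y$ by a nonsingular Hermitian or skew-Hermitian form on a finitely generated free $\C[\Gamma]$-module. Multiplying by $i$ in the skew case gives a matrix $h$ as in Theorem \ref{forms}. The signatures in the statement are invariant under algebraic cobordism. They are therefore the images of $\Sign(h)$ under $\sigma$, the trivial representation and the canonical trace, respectively.

By Theorem \ref{forms}, $\Sign(h)=\mu(z)$ for some $z$. The canonical trace is rational on the image of $\mu$ by \cite{Luck}. If $\Gamma$ is torsion-free, then $z\in K_0(B\Gamma)$ is represented by a twisted Dirac operator on a closed manifold over $B\Gamma$. By the index theorem, twisting this operator with a flat bundle of rank $k$ multiplies its index by $k$. By Atiyah's theorem \cite{At}, its $L^2$-index equals its index.
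\end{proof}

\subsection{Homotopy invariance}

The reduction to Theorem \ref{poincare} is a bordism argument of the kind used in \cite{Wei,PS}. Some authors, including \cite{DG}, add dimensions of kernels to the $\eta$-invariants. For the signature operator these are twisted Betti numbers, so the choice does not affect homotopy invariance.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{ce} we may assume the convex Baum-Connes property. Let $X=M'\,\dot\cup\,(-M)$, with its map to $B\Gamma$.

The rational bordism group $\Omega_*^{SO}(B\Gamma)\otimes\Q$ is a free module over $\Omega_*^{SO}\otimes\Q$. A basis is given by any family of manifolds $(N_\alpha,f_\alpha)$ whose fundamental classes map to a basis of $H_*(B\Gamma;\Q)$. Write $[X]=\sum_\alpha[N_\alpha,f_\alpha]\,q_\alpha$. By Lemma \ref{novikov}, the higher signatures of $X$ vanish, that is,
\[\sum_\alpha\sign(q_\alpha)\,(f_\alpha)_*\big(L(N_\alpha)\cap[N_\alpha]\big)=0.\]
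The homology classes in this sum are linearly independent, as their leading terms are. Hence $\sign(q_\alpha)=0$ for all $\alpha$.

By Kahn's theorem \cite{Kahn}, the only rational combinations of Pontryagin numbers that are oriented homotopy invariants are the multiples of the signature. Equivalently, the kernel of the signature on $\Omega^{SO}_{4j}\otimes\Q$ is spanned by differences $[Q']-[Q]$ of oriented homotopy equivalent manifolds. There is thus a compact oriented manifold $W$ over $B\Gamma$ whose boundary consists of $l\ge1$ copies of $X$ and finitely many pairs
\[(N_\alpha\times Q')\,\dot\cup\,-(N_\alpha\times Q),\qquad Q'\simeq Q.\]
Both invariants satisfy the product formula $\rho(N\times Q)=\rho(N)\,\sign(Q)$, so these pairs contribute zero. The signature theorem for manifolds with boundary \cite{APS2} gives
\begin{equation}\label{aps}
l\big(\rho_\sigma(M',f\circ u)-\rho_\sigma(M,f)\big)=\pm\big(\sign_\sigma(W)-k\,\sign(W)\big).
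\end{equation}
Its $L^2$-version \cite{Ram,LS} gives the same formula for $\rho_{(2)}$, with $\sign_{(2)}(W)-\sign(W)$ on the right.

The boundary components of $W$ are matched in pairs by homotopy equivalences over $B\Gamma$. Attaching their mapping cylinders to $W$ produces a finite oriented Poincar\'e complex $Y$ over $B\Gamma$. The cylinders have zero intersection form. By Novikov additivity for Poincar\'e pairs (see \cite{LS} for the $L^2$-case), $Y$ and $W$ have the same ordinary, twisted and $L^2$-signatures. By Theorem \ref{poincare}, the right hand sides of \eqref{aps} and of its $L^2$-version are rational, and they vanish if $\Gamma$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{image}]
The group $\Gamma=\sigma(\pi_1(M))$ is finitely generated and linear, so it coarsely embeds into Hilbert space \cite{GHW}. Apply Theorem \ref{main} to the induced map $M\to B\Gamma$ and the inclusion $\Gamma\subseteq U(k)$.
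\end{proof}

\begin{remark}
The proofs in this section use only the injectivity of $\mu$ and the conclusion of Theorem \ref{forms}. Both hold trivially when $\mu$ is an isomorphism, so they also recover Keswani's theorem in its original form, without coefficients. The torsion-free assumption cannot be dropped: if $\pi_1(M)$ has torsion and $\dim M=4m-1\ge7$, then $\rho_{(2)}$ is not a homotopy invariant \cite{CW}.
\end{remark}

\begin{remark}\label{finalremark}
The conjectures of Weinberger and Mathai for arbitrary torsion-free groups are not settled here. Propositions \ref{transfer} and \ref{lift} hold for every countable group and every compact convex metrizable $\Gamma$-space $P$. The hypothesis on $\Gamma$ enters at two points only: the class $\xi$ must map into the image of $\mu_B$, and the higher signatures must be homotopy invariant. We do not know how to remove it at either point.
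\end{remark}

\end{document}
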